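\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof~:}\hskip.5cm}{~$\Box$\medskip}

\def\kk{\Bbbk}
\def\CM{\mathbb{C}}\def\ZM{\mathbb{Z}}\def\PM{\mathbb{P}}\def\DM{\mathbb{D}}
\def\AC{\mathcal{A}}\def\BC{\mathcal{B}}\def\CC{\mathcal{C}}\def\EC{\mathcal{E}}
\def\LC{\mathcal{L}}\def\MC{\mathcal{M}}\def\NC{\mathcal{N}}\def\OC{\mathcal{O}}
\def\SC{\mathcal{S}}\def\TC{\mathcal{T}}\def\XC{\mathcal{X}}\def\YC{\mathcal{Y}}
\def\mG{\mathfrak{m}}\def\iG{\mathfrak{i}}\def\gl{\mathfrak{gl}}
\def\IC{\mathbf{IC}}\def\St{\mathbf{St}}
\def\a{\alpha}\def\b{\beta}\def\l{\lambda}\def\L{\Lambda}
\def\le{\leqslant}\def\ge{\geqslant}
\def\pD{{}^{p}\!D}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Rep}{Rep}
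\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\PCoh}{PCoh}

\title{Decomposition numbers of the classical nilpotent cones\\ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We describe the simple perverse sheaves on the nilpotent cones of the
symplectic and orthogonal groups, with coefficients in the bad
characteristic $2$. They arise, through an exact functor, from the simple
perverse coherent sheaves on the variety of square-zero matrices in
characteristic $2$. The Euler characteristics of all their stalks, and hence
all the decomposition numbers, are read off from the characters of these
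coherent sheaves. A large part of the answer is a product formula involving
only simple modules for general linear groups.
\end{abstract}

\section*{Introduction}

Let $H$ be one of the complex groups $Sp_D$ or $O_D$, and let $\NC$ be the
nilpotent cone of its Lie algebra. The orbits $\OC_\l$ are labelled by their
Jordan types. Fix an algebraically closed field $\kk$ of characteristic $2$,
the bad prime for $H$. The component groups of the centralizers are
$2$-groups, so the simple equivariant perverse $\kk$-sheaves on $\NC$ are the
$\IC(\OC_\l,\kk)$. Let $\chi_{\l\mu}$ be the Euler characteristic of the
stalk of $\IC(\OC_\l,\kk)$ at a point of $\OC_\mu$. These integers are the
subject of this article. Knowing them is the same as knowing the
decomposition numbers $d_{(\l,\LC),\mu}$ of \cite{DEC}. Indeed, for a local
system $\LC$ in characteristic zero we have
\begin{equation}\label{dec}
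\chi\big(\IC(\OC_\l,\LC)_{\mu'}\big)=\sum_\mu d_{(\l,\LC),\mu}\ \chi_{\mu\mu'},
\end{equation}
the left-hand side is given by the Lusztig--Shoji algorithm \cite[\S 24]{CS},
and the matrix $(\chi_{\mu\mu'})$ is unitriangular.

Choose an even integer $n=2m$. A \emph{type} is a weakly decreasing sequence
$\nu\in\ZM^n$ in which each even integer occurs an even number of times.
Completing $\l$ by zeros, we attach to $\OC_\l$ the type
\[
\nu(\l)=\l-(1,\ldots,1),\qquad \nu(\l)=\l,\qquad \nu(\l)=(\l_1,\ldots,\l_{n-1},-1),
\]
for $Sp_D$, for $O_D$ with $D$ even, and for $O_D$ with $D$ odd respectively.
Any $n$ for which this makes sense is allowed. Put
$2\rho_k=(k-1,k-3,\ldots,1-k)$ and $\rho=\rho_n$. Removing as many pairs of
equal entries as possible, we write a type uniquely as
\[
\nu=\a\cup\a\cup(2\b+2\rho_{n-2r}),
\]
where $\a$ and $\b$ are dominant weights of $GL_r$ and $GL_{n-2r}$. We write
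$\nu=(r,\a,\b)$, and we call $\nu$ \emph{regular} if $r=0$.

Now let $G=GL_n$ over $\kk$, and let $Z\subset\gl_n$ be the variety of
matrices $x$ with $x^2=0$. The matrices of rank $r$ form an orbit $Z_r^\circ$,
of dimension $2d_r=2r(n-r)$, with closure $Z_r$. The reductive quotient of the
centralizer is $GL(\im x)\times GL(\Ker x/\im x)=GL_r\times GL_{n-2r}$. Let
$\PCoh(Z)$ be the category of $G$-equivariant perverse coherent sheaves for
the middle perversity \cite{ArB}. Its simple objects are indexed by the types:
\[
M_\nu=\IC\big(Z_r^\circ,\ L(\a)\otimes L(\b)\big),\qquad \nu=(r,\a,\b).
\]
Here $L$ denotes a simple module, and $M_\nu$ is generically in degree $-d_r$.
A coherent sheaf on $Z$ is finite over the polynomial ring $R_0$ in the
off-diagonal entries. Thus a coherent complex $M$ has a character
\[
\ch M=\sum_i(-1)^i\ch\Tor_i^{R_0}(M,\kk)\Big/\prod_{i\ne j}(1-t_i/t_j).
\]
To expand it, put $t_i=u_i^2$, $[ij]=u_i/u_j-u_j/u_i$,
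$\Delta=\prod_{i<j}[ij]$, and
\[
\varphi_p(u_1,u_2)=\frac{(u_1u_2)^p}{[12]}\times
\begin{cases}2&\text{if $p$ is even,}\\ u_1/u_2+u_2/u_1&\text{if $p$ is odd.}\end{cases}
\]
For $\nu=(r,\a,\b)$ and $a=2\b+2\rho_{n-2r}$, we set
\[
R_\nu=\frac{1}{2^r\,|\mathrm{Stab}_{\mathfrak S_r}\a|\ \Delta}
\sum_{w\in\mathfrak S_n}\mathrm{sgn}(w)\,
w\Big(\prod_{i=1}^r\varphi_{\a_i}(u_{2i-1},u_{2i})\prod_{j=1}^{n-2r}u_{2r+j}^{a_j}\Big).
\]
These functions are linearly independent. For $r=0$ we get the Weyl characters $s_\b$.

The types also index the orbits of a stack $\XC$ of Hermitian lattices, which
has the same singularities as $\NC$ (see section \ref{lattices}). Let
$\IC_\nu$ be its simple perverse sheaves and $\chi_{\nu\nu'}$ the Euler
characteristics of their stalks, so that $\chi_{\l\mu}=\chi_{\nu(\l)\nu(\mu)}$.
Our result is the following (see Theorem \ref{main}).

\medskip
\noindent{\bf Theorem~}
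{\it (i)~There is an exact functor $\Phi$ from $\PCoh(Z)$ to perverse
$\kk$-sheaves on $\XC$, commuting with the action of $\Rep G$, such that
$\Phi(M_\nu)\simeq\IC_\nu$ for every type $\nu$.

(ii)~The integers $\chi_{\nu\nu'}$ are given by
$\ \ch M_\nu=\sum_{\nu'}\chi_{\nu\nu'}R_{\nu'}$.

(iii)~Let $\nu=(r,\a,\b)$ and $\nu'=(r',\a',\b')$. If $r'>r$, then
$\chi_{\nu\nu'}=0$. If $r'=r$, then
\[
\chi_{\nu\nu'}=\dim L(\a)_{\a'}\cdot(L(\b):s_{\b'}),
\]
where the last factor is the coefficient of $s_{\b'}$ in $\ch L(\b)$.}
\medskip

Let us outline the proof. The Satake category $\Rep G$ acts on sheaves on
$\XC$, and a monodromy operator provides a matrix $s$ with $s^2=1$. As the
characteristic is $2$, the matrix $x=s-1$ lies in $Z$. This lets us tensor
perverse sheaves with coherent sheaves on $Z$, and $\Phi$ is obtained by
tensoring with the sheaf $\IC_{(0,\ldots,0)}$. Exactness is the difficult
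point. We compute Euler characteristics in section \ref{euler}, and show in
section \ref{cusp} that the distinguished orbits account for the point $x=0$.
In section \ref{completion} we use this to build a functor in the opposite
direction, whose exactness comes from the dimension formula for Springer
fibres of $G$. Section \ref{proof} compares the two functors, and section
\ref{cases} treats some families of orbits explicitly.

The problem goes back to Juteau, who computed the cohomology of the minimal
orbit \cite{MIN} as a first step towards the decomposition matrix of $\NC$. He
showed that this matrix contains that of the Weyl group, and found its entries
for the minimal and subregular degenerations, inside special pieces, and in
small rank \cite{DEC,THESE,MSC}. For the general linear group, Mautner \cite{MAU}
identified the whole category with modules over a Schur algebra. For our groups
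in characteristic $2$, Achar, Henderson, Juteau and Riche \cite{AHJR}
determined the cuspidal objects and the generalized Springer correspondence. We
know of no published description of the whole decomposition matrix.

The passage to lattices imitates Lusztig's in type $A$ \cite{GREEN}. The stack
$\XC$ is a twisted loop symmetric space. Such spaces have been studied with
coefficients of characteristic zero by Chen and Yi \cite{CY1,CY2}, who relate
their perverse sheaves to representations of symmetric subgroups of the dual
group; see also \cite{CHEN}. In our case these subgroups are the centralizers
of the involutions of $GL_n$, and $Z$ is what the involutions become modulo
$2$. We borrow the monodromy construction from \cite{GAI}, and the use of
de-equivariantization and Pl\"ucker relations from \cite{AB}. Proposition
\ref{CS} is an analogue of the geometric Casselman--Shalika formula
\cite{FGV,BGMRR}.

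As in type $A$, the theorem turns a topological problem into an algebraic one;
it does not give a closed formula. Corollary \ref{schur} shows that such a
formula would have to include the decomposition numbers of all the Schur
algebras in characteristic $2$. We obtain the Euler characteristics of the
stalks, not their individual cohomology groups, and we do not claim that $\Phi$
is an equivalence. The groups $SO_D$ and $Spin_D$ are covered by (\ref{dec}),
except that we do not separate the two halves of a very even orbit.

\section{Hermitian lattices and Hecke operators}\label{lattices}

\subsection{Lattices and nilpotent orbits}

Let $f\mapsto\bar f$ be the involution $z\mapsto-z$ of $\CM((z))$. A
\emph{Hermitian lattice} is a free $\CM[[z]]$-module $\L$ with a
non-degenerate sesquilinear form $h$, with values in $\CM((z))$, such that
$h(w,v)=-\overline{h(v,w)}$. It is an orthogonal sum of lines of norm $z^a$,
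with $a$ odd, and of hyperbolic planes with pairing $z^a$. It is therefore
classified by the exponents of the elementary divisors of its Gram matrix,
which form a type. The reductive quotient of its automorphism group is a
product of orthogonal and symplectic groups.

Let $\XC$ be the stack of Hermitian lattices of rank $n$. The types smaller
than a given one for the dominance order form a closed substack. As for the
affine Grassmannian, sheaves on it are sheaves on a stack of finite type,
obtained by keeping a finite jet of the Gram matrix.

\begin{lem}\label{smooth}
In any rank, let $\L^\#$ be the dual lattice. The space $\L^\#/\L$, with the
endomorphism $z$ and the form $\mathrm{Res}\,h$, defines a smooth morphism from
the substack where $h$ is integral and $|\nu|=D$ to $[\NC/O_D]$. It sends type
$\nu$ to Jordan type $\nu$. Replacing $h$ by $zh$, we get a smooth morphism to a
symplectic nilpotent cone, sending $\nu$ to $\nu+(1,\ldots,1)$.
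\end{lem}

\begin{proof}
The form $\mathrm{Res}\,h$ is symmetric and non-degenerate, and $z$ is
skew-adjoint for it. Suppose given a lattice over an Artin ring, and a lift $T$
of $\L^\#/\L$ with these structures to a nilpotent extension of the ring. Lift
the surjection $\L^\#\to\L^\#/\L$ to a surjection from a free module onto $T$;
its kernel is free and lifts $\L$. The polar part of the Gram matrix of $\L^\#$
has a lift prescribed by $T$. Lift its regular part arbitrarily, respecting the
symmetry. The pairing between the lifts of $\L$ and $\L^\#$ is then integral,
and it is perfect by Nakayama's lemma. The symplectic case is the same.
\end{proof}

Put $\delta(\nu)=\langle\rho,\nu\rangle-e(\nu)/2$, where $e(\nu)$ is the number
of even entries. For fixed $|\nu|$, this is the dimension of the corresponding
nilpotent orbit up to a constant, so its parity is constant. We use $\delta$ as
dimension function. Let $\CC$ be the bounded constructible derived category of
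$\kk$-sheaves on $\XC$ supported on finitely many orbits, and let $\AC$ be its
perverse heart. We denote by $I_\nu$, $\IC_\nu$ and $J_\nu$ the $!$-,
intermediate and $*$-extensions of $\kk[\delta(\nu)]$ from the orbit $\nu$. The
$\IC_\nu$ are the simple objects of $\AC$.

For $K\in\CC$, let $f_K(\nu)=(-1)^{\delta(\nu)}\chi(K_\nu)$. This identifies the
Grothendieck group with the finitely supported functions on the set of types.
We put $\chi_{\nu\nu'}=f_{\IC_\nu}(\nu')$. Lemma \ref{smooth} gives
$\chi_{\l\mu}=\chi_{\nu(\l)\nu(\mu)}$. (For odd $D$, use the lemma in rank $n-1$
to pass to a symplectic group, as in the column removal rule of \cite{KP}, and
then use it in rank $n$.)

\subsection{Hecke operators}

By the geometric Satake equivalence \cite{MV}, each $E\in\Rep G$ defines a
perverse sheaf $\SC_E$ on the affine Grassmannian $\Gr_\L$ of lattices in
$\L[z^{-1}]$. Convolution gives a monoidal action of $\Rep G$ on $\CC$, with
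\[
(E\star K)_\L=R\Gamma(\Gr_\L,\SC_E\otimes K).
\]
We normalize it so that the natural representation $V$ corresponds to the
lattices containing $\L$ with colength one. The functor $E^*\star-$ is left and
right adjoint to $E\star-$. If $K$ is supported on types $\le\nu$ and $E$ has
highest weight $\mu$, then $E\star K$ is supported on types $\le\nu+2\mu$.

We call a type \emph{very regular} if its successive differences are large
compared with the weights of the representations under discussion.

\begin{lem}\label{pieri}
Let $\nu$ and $\nu'$ be regular, and put $\mu=(\nu'-\nu)/2$. Assume either that
$E=\wedge^aV$, or that $\nu'$ is very regular.

(i) The stalk of $E\star I_\nu$ at $\nu'$ is the weight space $E_\mu$, placed in
degree $-\delta(\nu')$.

(ii) Let $Q$ have highest weight $\eta$, with $\dim Q_\eta=1$, and let $\nu'$ be
very regular. Apply $E\star-$ to the map $I_{\nu+2\eta}\to Q\star I_\nu$ given by
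the open orbit. On the stalks at $\nu'$ we obtain an injection, with image
$E_{\mu-\eta}\otimes Q_\eta\subset(E\otimes Q)_\mu$.
\end{lem}

\begin{proof}
(i) Take a lattice with an orthogonal basis $(e_i)$ of norms $z^{\nu'_i}$. Its
affine Grassmannian is the union of the semi-infinite orbits $S_\xi$, where
$S_\xi$ consists of the lattices with a basis
$f_i=z^{-\xi_i}(e_i+\sum_{j<i}c_{ij}e_j)$. On the support of $\SC_E$ we can
bound the poles of the $c_{ij}$ in terms of $E$, and we can take them without
poles if $E=\wedge^aV$. Then $h(f_i,f_i)$ has valuation $\nu'_i-2\xi_i$, and for
$i\ne j$ the valuation of $h(f_i,f_j)$ exceeds the mean of those of
$h(f_i,f_i)$ and $h(f_j,f_j)$. So the type is the weakly decreasing sequence
$\nu'-2\xi$. The stalk is thus $R\Gamma_c(S_\mu,\SC_E)[\delta(\nu)]$, which is
$E_\mu[2\langle\rho,\mu\rangle+\delta(\nu)]$ by \cite{MV}.

(ii) Stratify the convolution space by the orbit $S_\xi$ containing the
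intermediate lattice. By (i), all the strata contribute in the same degree, and
our map is the inclusion of the contribution of the open stratum
$\xi=\mu-\eta$. The other strata lie over a closed union $Y$ of semi-infinite
orbits. The isomorphism $H^*(\SC_E*\SC_Q)\simeq H^*(\SC_E)\otimes H^*(\SC_Q)$ is
obtained by moving the second modification away, so it is compatible with
restriction of the first factor to $Y$. This restriction kills $E_{\mu-\eta}$.
Hence the image contains $E_{\mu-\eta}\otimes Q_\eta$, and the dimensions agree.
\end{proof}

\subsection{The involution}

For $u\in\CM$, consider the vector bundles of rank $n$ on the formal
neighbourhood of the zeros of $z(z^2-u)$, with a form as above which is defined
and non-degenerate outside these zeros. They form a stack $\YC$ over the
$u$-line, with $\YC_0=\XC$. If $u=t^2\ne0$, then $\YC_u$ is the product of $\XC$
and the local Hecke stack at $t$. Indeed, near $\pm t$ the form is just a
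modification between the bundle at $t$ and the dual of the bundle at $-t$.

Given $K\in\CC$, pull it back to the family of forms with no singularity
outside $z=0$. Pass to the $t$-line, and apply the Hecke operator of $E$ at the
point $z=t$. The result is a proper direct image of a universally locally
acyclic complex. Its fibre is $E\star K$ for $t=0$, and $K\boxtimes\SC_E$ for
$t\ne0$. So $E\star K$ is the complex of nearby cycles of $K\boxtimes\SC_E$. It
follows that $E\star-$ is $t$-exact up to a shift on each component, and Lemma
\ref{pieri} shows that the shift is zero.

The sheaf $\SC_V$ is constant on the locus where the determinant of the form has
simple zeros at $\pm t$ and the form has no pole there. It does not depend on
the choice of the square root $t$. Hence $V\star K$ is also a complex of nearby
cycles over the $u$-line. Let $s$ be its monodromy. The monodromy over the
$t$-line is trivial, so $s^2=1$. We put $x=s-1$; thus $x^2=0$.

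The Hecke operators at $z=0$ act on the whole family, and commute with nearby
cycles and their monodromy. So $s$ is an endomorphism of $V\star-$ as a
$\Rep G$-linear functor. The linear structure here is the one given by the
commutativity constraint of $\Rep G$, since both are defined by moving $V$ away
from the origin. All this holds at the level of stable $\infty$-categories: we
have only used the six operations, and isomorphisms between perverse sheaves on
Beilinson--Drinfeld Grassmannians.

\begin{lem}\label{nonzero}
If $\nu$ is not regular, then $x$ is non-zero on $V\star\IC_\nu$.
\end{lem}

\begin{proof}
Write $\nu=(a,a)\cup\nu'$. Let $y_t\in\YC_{t^2}$ be the orthogonal sum of a fixed
form of type $\nu'$ and of the hyperbolic plane with pairing $z^a(z-t)$. The
group $\CM^*$ acts on the plane with weights $\pm1$, and we take
$\CM^*$-equivariant stalks. The paths $y_t$ and $y_{-t}$, for small $t>0$, define
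two restriction maps on the stalk of the nearby cycles at $y_0$. A half-turn of
$t$ exchanges the paths, so $s$ exchanges the kernels of these two maps.

This stalk is a shift of $H^*_{\CM^*}(\PM^{n-1},\IC_\nu)$, where $\PM^{n-1}$
parametrizes the lattices containing $y_0$ with colength one. The two maps are
the restrictions to the two isolated fixed points obtained by enlarging one of
the isotropic lines of the plane. Both points have type $\nu$. By the
localization theorem, the kernels are different.
\end{proof}

\subsection{Tensor products with coherent sheaves}\label{tensor}

Let $\CC^\natural$ be the category of $\kk[G]$-modules in $\Ind\CC$, and put
$K^\natural=\kk[G]\star K$. This functor is $t$-exact and faithful on $\AC$. We
have $(E\star K)^\natural=E\otimes K^\natural$. For $K,K'\in\AC$, the space
$\Hom(K^\natural,K'^\natural)$ is a rational $G$-module with invariants
$\Hom(K,K')$.

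As $x$ is $\Rep G$-linear, it becomes a matrix whose entries are endomorphisms of
the identity functor of $\CC^\natural$. These endomorphisms form an
$E_2$-algebra, whose multiplication is a morphism of $E_1$-algebras. So the
entries define an action of the polynomial ring $R=\kk[\gl_n]$ on the identity
functor, at the level of complexes. For $K\in\AC$, it is simply a $G$-equivariant
homomorphism $R\to\End(K^\natural)$. If $P$ is a complex of equivariant
$R$-modules of the form $E\otimes R$, we can therefore replace each term by
$E\star K$. We get a complex $P\otimes K$ in $\AC$.

Let $\iG_r\subset R$ be the ideal of $Z_r$, and put $\mG=\iG_0$. The image
$\iG_rK$ is a subobject of $K$. Since $x^2=0$, every simple object is killed by
$\iG_m$.

Verdier duality exchanges $I_\nu$ and $J_\nu$. It is compatible with the Hecke
operators through the usual contravariant duality of $\Rep G$. It inverts the
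monodromy, so it replaces $x$ by its transpose. This preserves each $\iG_r$.

\section{Euler characteristics}\label{euler}

\subsection{Constructible functions}

For $K\in\CC$, we put $\ch K=\sum_\nu f_K(\nu)R_\nu$.

\begin{prop}\label{char}
(i) We have $\ch(E\star K)=\ch E\cdot\ch K$.

(ii) Expand $\Delta\cdot\ch K$ in the domain $|u_1|\gg\cdots\gg|u_n|$. If $\l$ is a
regular type, then the coefficient of $u^\l$ is $f_K(\l)$.
\end{prop}

\begin{proof}
Give $\CM((z))^n$ an orthogonal basis $(e_i)$ of norms $z$. For
$\l=2\mu+(1,\ldots,1)$, where $\mu\in\ZM^n$ is arbitrary, let $T_\l$ be the set of
lattices with a basis $z^{\mu_i}(e_i+\sum_{j>i}c_{ij}e_j)$. Bounding the type
bounds the poles of the $c_{ij}$, starting from the last vector. So a finitely
supported function $f$ has an integral $c_\l(f)$ over $T_\l$, with respect to the
Euler characteristic. The weight functors of \cite{MV} and Fubini's theorem give
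\[
c_\l(f_{E\star K})=\sum_\mu\dim E_\mu\ c_{\l-2\mu}(f_K).
\]

We compute $c_\l$ by passing to the fixed points of loop rotation, which
preserves types. These are the lattices for which $c_{ij}$ is constant, and zero
unless $\mu_i<\mu_j$. Hence $c_\l(f)=f(\l)$ if $\l$ is weakly decreasing. In rank
two, with $a>b$ and $p=(a+b)/2$, the fixed locus in $T_{(b,a)}$ is an affine line.
The type is $(p,p)$ at the two points where the first vector is isotropic, and
$(a,b)$ elsewhere. Thus $c_{(a,b)}(f)+c_{(b,a)}(f)=2f(p,p)$, and this also holds
for $a=b$.

In any rank, we deduce that
\[
c_{(\ldots,a,b,\ldots)}(f)+c_{(\ldots,b,a,\ldots)}(f)=2\,c_{\l'}\big(f(\,\cdot\,\cup(p,p))\big),
\]
where $\l'$ is obtained by deleting the adjacent entries $a$ and $b$. To see this,
integrate first along the unipotent radical of the parabolic subgroup with a
single $2\times2$ block in these positions. The result depends only on the type
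of the lattice of rank two. If this type is $(p,p)$, the lattice is a hyperbolic
plane, and the fixed points of its torus are its orthogonal sums with the
lattices of $T_{\l'}$.

Consider the Clifford algebra with generators $\psi_a$ ($a$ odd), central
elements $\pi_p$ ($p\in\ZM$), and relations
$\psi_a\psi_b+\psi_b\psi_a=2\pi_{(a+b)/2}$. Give the $\psi_a$ degree one and the
$\pi_p$ degree two. In degree $n$, it has a basis
$\pi_{\a_1}\cdots\pi_{\a_r}\psi_{a_1}\cdots\psi_{a_{n-2r}}$, with
$a_1>a_2>\cdots$, indexed by the types. So $f$ is a linear form on this space,
and we have shown that $c_\l(f)=f(\psi_{\l_1}\cdots\psi_{\l_n})$. For
$\psi(u)=\sum\psi_au^a$, the contraction of $\psi(u_1)\psi(u_2)$ is
\[
\sum_a\pi_a(u_1u_2)^a+2\sum_{a<b}\pi_{(a+b)/2}\,u_1^au_2^b=\sum_p\pi_p\,\varphi_p(u_1,u_2).
\]
Wick's formula now gives $\sum_\l c_\l(f)u^\l=\Delta\sum_\nu f(\nu)R_\nu$. Both
assertions follow.
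\end{proof}

\subsection{Residues}

Let $\phi$ be a rational function such that $\Delta^2\phi$ is a Laurent
polynomial; for example $\phi=R_\nu$. We define $\res_r\phi$ by restricting
\[
2^{-r}\,\phi\cdot\prod_{i\le r}[2i-1,2i]^2\prod_{i<i'\le r}[2i,2i']^4\prod_{i\le r,\ j>2r}[2i,j]^2
\]
to the subtorus where $u_{2i-1}=u_{2i}$ for $i\le r$. It is a function of
$y=(t_2,t_4,\ldots,t_{2r})$ and $t'=(t_{2r+1},\ldots,t_n)$. We write $m_\a$ for a
monomial symmetric function.

\begin{lem}\label{res}
(i) Let $\nu=(r,\a,\b)$. Then $\res_rR_\nu=m_\a(y)s_\b(t')$, and
$\res_{r'}R_\nu=0$ for $r'>r$.

(ii) Let $M$ be an equivariant coherent complex supported on $Z_r$. Then
$(-1)^{d_r}\res_r\ch M$ is the character of its restriction to $Z_r^\circ$, viewed
as a virtual representation of $GL_r\times GL_{n-2r}$. Moreover,
$\res_{r'}\ch M=0$ for $r'>r$.
\end{lem}

\begin{proof}
(i) A term of $R_\nu$ contributes to $\res_{r'}$ only if each of the pairs
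$\{2i-1,2i\}$, $i\le r'$, carries a factor $\varphi_p$. Now
$[12]\varphi_p=2t_2^p$ when $u_1=u_2$, and the formula follows.

(ii) The variety $Z_r$ has the resolution
\[
\pi:T^*\Gr(r,n)=\{(U,x)\mid\im x\subset U\subset\Ker x\}\longrightarrow Z_r.
\]
The representation ring of $GL(U)\times GL(V/U)$ surjects onto that of
$GL_r\times GL_{n-2r}$. So the Grothendieck group of $Z_r$ is spanned by the
classes $R\pi_*\EC$, where $\EC$ comes from such a representation, and by the
Grothendieck group of $Z_{r-1}$. By the fixed point formula,
\[
\ch R\pi_*\EC=(-1)^{d_r}\sum_{|I|=r}\ \ch\EC(t_I;t_{I^c})\prod_{i\in I,\ j\notin I}[ij]^{-2}.
\]
A term contributes to $\res_{r'}$ only if $I$ contains exactly one element of
each of the $r'$ pairs. For $r'>r$ there is no such $I$. For $r'=r$ there are
$2^r$ of them, and we get $(-1)^{d_r}\ch\EC(y;y,t')$.
\end{proof}

By (i), the $R_\nu$ are linearly independent. So $\ch$ is injective on the
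Grothendieck group of $\AC$.

\section{Distinguished orbits}\label{cusp}

Let $\AC_0\subset\AC$ consist of the objects all of whose composition factors
have regular type, and put $\St=\IC_{2\rho}$.

Multiplying the forms by a power of $z^2$, we may regard a regular type as a
distinguished orbit of a symplectic group. In characteristic $2$, the simple
perverse sheaves attached to these orbits are all cuspidal
\cite[\S 1.4 and \S 7]{AHJR}. By $\CM^*$-localization, parabolic restriction acts
on stalk Euler characteristics by restriction of functions to the Levi
subalgebra. Hence $\chi_{\nu\nu'}=0$ if $\nu$ is regular and $\nu'$ is not. Thus
$\ch\St=1$, and the characters of the objects of $\AC_0$ span the ring of
characters of $G$. By Proposition \ref{char}, the Hecke operators preserve
$\AC_0$.

\begin{prop}\label{CS}
(i) We have $\End(\St^\natural)=\kk$. Hence the functor $E\mapsto E\star\St$ is
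fully faithful.

(ii) We have $L(\b)\star\St\simeq\IC_{2\b+2\rho}$. Hence the image of this functor
is closed under subquotients.

(iii) An object of $\AC$ lies in $\AC_0$ if and only if it is killed by a power
of $\mG$.
\end{prop}

\begin{proof}
(i) Let $T$ be a tensor product of modules $\wedge^aV$ and $\det^{-1}$. We claim
that
\[
\dim\Hom(T\star I_{2\b+2\rho},\St)\le(\ch T\cdot s_\b:s_0).
\]
This is clear if $T$ is trivial, and a factor $\det^{-1}$ merely shifts the types.
Let $T=T'\otimes\wedge^aV$. We must bound
$\Hom(\wedge^aV\star I_{2\b+2\rho},\,T'^*\star\St)$. Filter the first argument by
orbits. All the pieces lie in non-positive perverse degrees. A piece on a
non-regular orbit has no non-zero map to an object of $\AC_0$. By Lemma
\ref{pieri}, the pieces on regular orbits are the $I_{2\b'+2\rho}$ for which
$s_{\b'}$ occurs in Pieri's rule. The claim follows by induction.

Put $B^0=\End(\St^\natural)\supset\kk$. As $T$ is a tilting module, the case
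$\b=0$ gives
\[
\dim\Hom_G(T,B^0)=\dim\Hom(T\star\St,\St)\le\dim\Hom_G(T,\kk).
\]
So every map $T\to B^0$ has image in $\kk$. But every finite dimensional module
$E$ is a quotient of a direct sum of such modules $T$. Indeed, for a large
Steinberg module $S$, Kempf's vanishing theorem shows that $S\otimes E$ and its
dual have good filtrations. So $S^*\otimes S\otimes E$ is tilting, and hence is a
summand of such a sum \cite[II.E]{JAN}. Therefore $B^0=\kk$.

(ii) We use induction on $\b$. The object $L(\b)\star\St$ has character
$\ch L(\b)$. So $\IC_{2\b+2\rho}$ occurs in it once, and its other composition
factors are of the form $L(\b')\star\St$ with $\b'<\b$. By (i), these cannot occur
in its head or in its socle. So it is simple.

(iii) By (i), $\mG$ kills $\St$, and hence every simple object of $\AC_0$. The
converse is Lemma \ref{nonzero}.
\end{proof}

\section{Completion at the origin}\label{completion}

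\subsection{The functor $\Psi$}

The dg-algebra $B=\RHom(\St^\natural,\St^\natural)$ has no negative cohomology, and
$H^0(B)=\kk$. So it has a module, again denoted by $\kk$, whose cohomology is
one-dimensional and in degree zero. To construct it, start from $B$, attach
cells along a basis of the positive cohomology, and iterate. It maps
isomorphically to any other such module, since the obstructions lie in the
positive cohomology of the target. We put
\[
\Theta K=\RHom(\St^\natural,K^\natural)\otimes^L_B\kk.
\]
This is a complex of $R$-modules. We have $\Theta\St=\kk$, so $\Theta$ restricts
to an exact and faithful functor $\omega$ on $\AC_0$ and on $\Ind\AC_0$.

The functor $\Theta$ does not take values in $G$-modules. However, each
$g\in G(\kk)$ acts on $\CC^\natural$, fixing the objects $K^\natural$. By the
uniqueness of the module $\kk$, the functor
$\RHom(\St^\natural,-)\otimes^L_B\kk$ is isomorphic to its twist by $g$.

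Let $P_j$ be the Koszul complex on the $2^j$-th powers of the entries of $x$, and
let $P_j^*$ be its dual. For $K\in\AC$, the cohomology of $P_j^*\otimes K$ lies in
$\AC_0$, by Proposition \ref{CS} (iii). We put
\[
H^i_\mG K=\varinjlim H^i(P_j^*\otimes K)\in\Ind\AC_0.
\]
As $\mG$ kills $\St$, the projective system $P_j\otimes\St$ is isomorphic to $\St$.
By adjunction, $\Theta K=\varinjlim\Theta(P_j^*\otimes K)$, so
$H^i\Theta K=\omega(H^i_\mG K)$. Moreover,
$P_0^*\otimes_R\Theta K=\Theta(P_0^*\otimes K)$ has finite dimensional cohomology.
So $\Theta K$ has Artinian cohomology, in degrees between $0$ and $n^2$.

Let $\hat R$ be the completion of $R$ at $\mG$, and write
$(-)^\vee=\RHom(-,\hat R)[n^2]$. For $K\in\CC$, we define
\[
\DM K=(\Theta K)^*,\qquad\Psi K=(\DM K)^\vee.
\]
These are bounded complexes of $\hat R$-modules with finitely generated
cohomology, supported on the completion $\hat Z$ of $Z$. By local duality,
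$\Psi K$ is the derived completion of $\Theta K$, and
$\Theta K=R\Gamma_\mG\Psi K$. We have $\Psi(P\otimes K)=P\otimes_R\Psi K$. Since
$\Psi$ has bounded amplitude on $\AC$, it extends to $D^-(\AC)$.

\subsection{Equivariant classes}

Let $K^G(Z)$ be the Grothendieck group of equivariant coherent sheaves supported
on $Z$. The following lemma, modelled on the associated cycles of \cite{VOG},
makes up for the lack of equivariance of $\Psi$.

\begin{lem}\label{gr}
Let $N\in\Ind\AC_0$ be such that $\omega(N)^*$ is finitely generated over
$\hat R$. One can attach to $N$ a class $[N]\in K^G(Z)$, which is additive in
exact sequences, with $[E\star N]=[E^*][N]$ and $[\St]=[\kk]$. It is the class of
a sheaf with the same dimension and multiplicity as $\omega(N)^*$.
\end{lem}

\begin{proof}
Call an increasing filtration of $N$ good if it is dual, under $\omega$, to an
$\mG$-stable filtration. The subobjects killed by the powers of $\mG$ form a good
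filtration. The associated graded object of a good filtration embeds in
$R^*\star N'$, where $R^*$ is the graded dual and $N'\in\AC_0$ is graded. Take a
composition series of $N'$. By Proposition \ref{CS}, we get a finite filtration
of $\mathrm{gr}\,N$ whose subquotients have the form $M^*\star\St$, where $M$ is a
finitely generated graded equivariant $R$-module. Let $[N]$ be the sum of the
classes of these modules $M$.

Any two such filtrations of $\mathrm{gr}\,N$ have a common refinement. Any two good
filtrations of $N$ are joined by a chain of good filtrations with
$F_j\subset F'_j\subset F_{j+1}$ at each step, and such a step does not change the
sum. So $[N]$ is well defined. It is additive by the Artin--Rees lemma. The last
assertion follows by comparing Hilbert functions.
\end{proof}

For $K\in\AC$, put $\kappa(K)=\sum_i(-1)^i[H^i_\mG K]$. This is additive in $K$. If
a bar denotes the substitution $t\mapsto t^{-1}$, then
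\begin{equation}\label{kappa}
\ch\kappa(K)=\overline{\ch K}.
\end{equation}
Indeed, this holds for $\St$, and both sides are multiplied by $\overline{\ch E}$
when we apply $E\star-$. Moreover, a non-zero multiple of $\Delta^2\cdot[K]$ is a
combination of classes $[E\star\St]$, since $\Delta^2R_\nu$ is a symmetric Laurent
polynomial. In particular, \emph{$\Psi K\ne0$ for every non-zero $K\in\AC$.}

\subsection{Perversity}

Let $y$ be a point of $\hat Z$ lying over $Z_r^\circ$, and put
$c(y)=2d_r-\dim\bar y\ge0$. We say that a complex $M$ on $\hat Z$ is in $\pD^{\le0}$
at $y$ if $H^i(M)_y=0$ for $i>-d_r$. We say that it is in $\pD^{\ge0}$ at $y$ if
$M^\vee$ is in $\pD^{\le0}$ there. By local duality, this means that $H^i_y(M)=0$
for $i<c(y)-d_r$. We call $M$ \emph{perverse} if both conditions hold everywhere.
For the completion of an equivariant complex, this is the condition which
defines $\PCoh(Z)$. A complex which is everywhere in $\pD^{\le0}$ and in
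$\pD^{\ge1}$ is zero, as one sees at a generic point of its support.

\begin{theo}\label{perverse}
For $K\in\AC$, the complex $\Psi K$ is perverse.
\end{theo}

\begin{proof}
Put $\eta=(n-1,\ldots,1,0)$, and let $Q$ be the induced module of highest weight
$\eta$. The flag variety $\BC$ of $G$ is embedded in $\PM=\mathrm{Proj}\Sym Q$. Fix
a type $\nu$ which is very regular with respect to the exterior powers of $Q$, and
put $J^a=J_{\nu+2a\eta}$ for $a\ge0$. In the first three steps we prove that
$\DM J^a\in\pD^{\le0}$ for large $a$.

\emph{Step 1: a graded module.} The object $\Sym^aQ\star J^0$ is supported on types
$\le\nu+2a\eta$. Restricting it to the open orbit and taking the direct image, we
get $J^a$. These localizations are compatible with the action of $\Sym Q$, because
$Q\star-$ takes types $<\nu+2a\eta$ to types $<\nu+2(a+1)\eta$. So
$J^\bullet=\bigoplus J^a$ is a graded module over $\Sym Q$.

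Consider its Koszul complex in degree $a\ge\dim Q$, with terms
$\wedge^jQ\star J^{a-j}$. These terms have costalks only at very regular types. By
the Verdier dual of Lemma \ref{pieri}, the sum of the costalks of the $j$-th term
is $\wedge^jQ$, in perverse degree zero. Moreover, each differential has the same
rank as contraction with the highest weight coordinate. So this Koszul complex is
zero in $\CC$.

It follows that $\Psi J^\bullet$ is a complex of graded $\Sym Q\otimes\hat R$-modules
with bounded and finitely generated cohomology. Let $\LC'$ be the corresponding
coherent complex on $\PM\times\Spec\hat R$, and let $\LC$ be its Grothendieck dual.
For large $a$, we have $R\Gamma(\LC'(a))=\Psi J^a$, and therefore
\begin{equation}\label{sections}
R\Gamma(\LC(-a))=\DM J^a.
\end{equation}

\emph{Step 2: the support.} Let $E\subset\Sym^bQ$ be the component of degree $b$ of
the ideal of $\BC$. All its weights are smaller than $b\eta$, so every map
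$E\star J^a\to J^{a+b}$ is zero. Hence $\LC'$ is supported over $\BC$.

The space $\Hom(Q\star J^a,J^{a+1})$ is spanned by the action map $q$. As $Q$ is a
polynomial representation, the matrix $s=1+x$ induces a unipotent endomorphism
$s_Q$ of $Q\star J^a$. So $q\circ s_Q=q$. This means that, on the support of $\LC'$,
the flag is fixed by $s$. Thus $\LC'$ and $\LC$ are supported on the Springer
resolution of $G$.

\emph{Step 3: the top degree.} Let $t$ be the largest degree in which $\LC$ has
cohomology. The complex $R\Gamma_\mG\LC'$, regarded on $\PM$, is the complex $\TC$
associated with the graded $\Sym Q$-module $\Theta J^\bullet$. It lies in degrees
$\ge0$, since each $J^a$ lies in non-negative perverse degrees. It is isomorphic to
its translates by $G(\kk)$.

Let $p$ be a point of $\BC\times\{0\}$. By local duality, the top degree of $\LC_p$
is $-\dim\bar p-i$, where $i$ is the lowest degree of $R\Gamma_p\TC$. So it takes
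the same value at all closed points $p$. This value is $t$, because every non-empty
closed subset of $\PM\times\Spec\hat R$ meets the closed fibre. The support of
$H^t\LC$ therefore contains the generic point of $\BC\times\{0\}$. At that point we
find $t\le-\dim\BC$.

The Springer fibres over $Z_r^\circ$ have dimension $\dim\BC-d_r$. By
(\ref{sections}) and Step 2, at a point over $Z_r^\circ$ the complex $\DM J^a$ lies
in degrees at most $t+\dim\BC-d_r\le-d_r$, as claimed.

\emph{Step 4: $\DM K\in\pD^{\le0}$ for all $K\in\AC$.} Let $K$ be simple. We first
show that, for a suitable very regular $\nu$ and for all $a$, it has a non-zero map
to some $E_a\star J^a$.

Let $u^\l$ be the lexicographically largest monomial in the expansion of
$\Delta\cdot\ch K$. Take a simple module $E$ whose highest weight $\mu$ has very
large successive differences. By Proposition \ref{char}, the type $\l+2\mu$ is in
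the support of $E\star K$. Choose $\nu\ge\l+2\mu$ maximal in this support. It is at
most $2\mu$ plus the type of $K$, so $\nu-2\mu$ is bounded independently of $\mu$,
and $\nu$ is very regular. On this orbit, $E\star K$ is a shifted local system whose
monodromy is a $2$-group, so it has a constant quotient. We get a map
$E\star K\to J^0$ which is non-zero on the orbit. The composite
$\Sym^aQ\star E\star K\to J^a$ is non-zero as well, and we conclude by adjunction.

Now fix a point $y$ over $Z_r^\circ$. Let $b$ be the smallest integer such that
$H^{-b}(\DM K)_y\ne0$ for some simple $K$, and take such a $K$. The cone of
$K\to E_a\star J^a$ lies in non-negative perverse degrees. By the choice of $b$, its
image under $\DM$ has no cohomology at $y$ in degree $1-b$. So
$E_a^*\otimes H^{-b}(\DM J^a)_y$ surjects onto $H^{-b}(\DM K)_y$. For large $a$,
Step 3 gives $b\ge d_r$.

\emph{Step 5: $\Psi K\in\pD^{\le0}$.} As $\omega$ is faithful, Step 4 says that
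$H^i_\mG K$ is killed by a power of $\iG_r$, where $r$ is the largest integer with
$d_r\le i$. Apply this to the Verdier dual of $K$. We find that the projective
system $H^{-i}(P_j\otimes K)$ is killed by a power of $\iG_r$. Hence so is
$H^{-i}\Psi K=\varprojlim\omega H^{-i}(P_j\otimes K)$.
\end{proof}

\begin{cor}\label{strict}
(i) If $K\in D^-(\AC)$ and $\Psi K$ is perverse, then $K\in\AC$.

(ii) If $K$ is simple and $\iG_rK\ne0$, then $\Psi K$ is in $\pD^{\le-1}$ and in
$\pD^{\ge1}$ at every point over $Z_r$.

(iii) If $K$ is simple and $r$ is the smallest integer with $\iG_rK=0$, then
$\kappa(K)$ is supported on $Z_r$, and $(-1)^{d_r}\kappa(K)$ restricts on
$Z_r^\circ$ to the class of a non-zero vector bundle. Its rank is the generic rank of
$H^{-d_r}\Psi K$.
\end{cor}

\begin{proof}
(i) Let $t$ be the top degree of $K$, and suppose that $t>0$. The truncation
triangle shows that $\Psi(H^tK)$ is in $\pD^{\le-1}$. It is also perverse, hence
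zero, which is absurd. So $t\le0$. The complex $\Psi(\tau_{<0}K)$ is then in
$\pD^{\le-1}$ and in $\pD^{\ge0}$, hence zero. The same argument, applied to the top
cohomology of $\tau_{<0}K$, shows that $\tau_{<0}K=0$.

(ii) Let $P$ be the Koszul complex on a $G$-stable space of generators of $\iG_r$.
Since $K$ is simple, $H^0(P\otimes K)=0=H^0(P^*\otimes K)$. So $P\otimes\Psi K$ and
$P\otimes\DM K$ are in $\pD^{\le-1}$. We conclude by Nakayama's lemma.

(iii) The complex $\Psi K$ is non-zero and supported over $Z_r$. By (ii), no generic
point of its support lies over $Z_{r-1}$. By perversity, such a point has $c(y)=0$,
and there $\Psi K$ and $\DM K$ are concentrated in degree $-d_r$. Now apply Lemma
\ref{gr}.
\end{proof}

\section{Perverse coherent sheaves}\label{proof}

Put $d=d_m$, $X=T^*\Gr(m,n)$ and $F=\IC_{(0,\ldots,0)}$. We will use the following
facts, which hold in every characteristic \cite{MvdK}: we have
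$R\pi_*\OC_X=\OC_Z$, and $Z$ is normal and Cohen--Macaulay. As $F$ is simple,
$F^\natural$ is a module over $\kk[Z]$. So $\Psi F$ is a complex of
$\OC_{\hat Z}$-modules.

\begin{prop}\label{free}
We have $\Psi F\simeq\OC_{\hat Z}[d]$.
\end{prop}

\begin{proof}
The orbit $(0,\ldots,0)$ is closed, so $\ch F=R_{(0,\ldots,0)}$. By (\ref{kappa}) and
Lemma \ref{res}, the class $(-1)^d\kappa(F)$ has rank one on the open orbit. By
Corollary \ref{strict}, the module $\MC=H^{-d}\Psi F$ has generic rank one, and
$\Psi F$ is in $\pD^{\le-1}$ and in $\pD^{\ge1}$ over $Z_{m-1}$. Perversity shows that
$\Psi F$ has no cohomology below degree $-d$. Over the open orbit, it shows that
$\Psi F=\MC[d]$, where $\MC$ is Cohen--Macaulay and thus a line bundle. Over
$Z_{m-1}$, we find that $\MC$ has depth at least two. So $\MC$ is the direct image of
this line bundle.

The line bundle extends to the regular scheme $X\times_Z\hat Z$. A line bundle on
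this scheme is determined by its restriction to the zero section, by the theorem on
formal functions and the vanishing of $H^1(X,\OC_X)$. So ours is a power of
$\det U$. Over the open orbit, $x$ identifies $V/U$ with $U$, so the square of
$\det U$ is trivial there. Thus $\MC$ is either $\OC_{\hat Z}$ or the direct image
of $\det U$.

Let us exclude the second case. The object $V\star F$ is supported on the closed
orbit $(1,1,0,\ldots,0)$. A lattice of this type is contained in exactly two
lattices of type $(0,\ldots,0)$, so $V\star F$ has length two. By Lemma
\ref{nonzero}, the periodic complex with terms $V\star F$ and differential $x$ is
exact. Let $y$ be a generic point of $\hat Z_{m-1}$. Since $d_{m-1}=d-1$, we have
$(\Psi F)_y=\MC_y[d]$. As $\Psi$ has bounded amplitude, the periodic complex with
terms $V\otimes\MC_y$ is exact too.

Near $Z^\circ_{m-1}$, we can split off from $V$ a free module of rank $m-1$ over
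$\kk[x]/(x^2)$. So $Z$ is smoothly equivalent there to the nilpotent cone of $\gl_2$.
The functions on this cone are the even polynomials in two variables $a,b$, with
$x=\left(\begin{smallmatrix}ab&a^2\\ b^2&ab\end{smallmatrix}\right)$. The direct
image of $\det U$ is the module of odd polynomials. On pairs of odd polynomials, the
kernel of $x$ consists of the $(aw,bw)$ with $w$ even, while its image consists only
of those with $w(0)=0$. This periodic complex is not exact. Hence
$\MC=\OC_{\hat Z}$.

It remains to show that $N=\tau_{>-d}\Psi F$ is zero. Suppose that $y$ is a generic
point of its support. It lies over $Z_r^\circ$ for some $r<m$, and $N_y$ has
cohomology of finite length, in degrees $\le-d_r-1$. But $R\Gamma_y\Psi F$ lies in
degrees $\ge1-d_r$. So does $R\Gamma_y\OC_{\hat Z}[d]$, which is concentrated in
degree $d-2d_r+c(y)$. Hence $N_y$ lies in degrees $\ge-d_r$, a contradiction.
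\end{proof}

Let $M$ be a bounded equivariant coherent complex on $Z$. Choose a resolution of
$M$, bounded above, by sheaves of the form $E\otimes\OC_Z$. Replacing each of them
by $E\star F$, we define
\[
\Phi M=M\otimes^L_{\OC_Z}F[-d]\ \in D^-(\AC).
\]
This does not depend on the resolution. Indeed, an acyclic complex of this form is
contractible once we forget the action of $G$, and $K\mapsto K^\natural$ is exact
and faithful. The functor $\Phi$ commutes with the action of $\Rep G$, and with the
operations $P\otimes-$ of \ref{tensor}.

\begin{theo}\label{main}
(i) The functor $\Phi$ is exact from $\PCoh(Z)$ to $\AC$, and
$\Phi M_\nu\simeq\IC_\nu$ for every type $\nu$.

(ii) We have $\ch M_\nu=\sum_{\nu'}\chi_{\nu\nu'}R_{\nu'}$.

(iii) Let $\nu=(r,\a,\b)$ and $\nu'=(r',\a',\b')$. Then $\chi_{\nu\nu'}=0$ if $r'>r$,
and $\chi_{\nu\nu'}=\dim L(\a)_{\a'}\cdot(L(\b):s_{\b'})$ if $r'=r$.
\end{theo}

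\begin{proof}
By Proposition \ref{free}, $\Psi\Phi M$ is the completion of $M$. So $\Phi$ is
$t$-exact, by Corollary \ref{strict} (i).

Let us compute characters. The object $\Phi\kk$ is killed by $\mG$, and its image
under $\omega$ is one-dimensional. So it is $\det^a\star\,\St$ for some $a$. As it is
supported on types with $|\nu|=0$, it is $\St$. For $M\in\PCoh(Z)$, exactness gives
$H^i_\mG\Phi M=\Phi H^i_\mG M$. By local duality, the class of this object is that of
$\mathrm{gr}_\mG H^{-i}(M^\vee)$, where $M^\vee$ is the Serre dual. By deformation to
the normal cone, it is also the class of $H^{-i}(M^\vee)$. Thus
$\kappa(\Phi M)=[M^\vee]$. Since $\ch M^\vee=\overline{\ch M}$, formula (\ref{kappa})
gives
\begin{equation}\label{same}
\ch\Phi M=\ch M.
\end{equation}

Now let $M=M_\nu$, with $\nu=(r,\a,\b)$. The composition factors of $\Phi M$ are
killed by $\iG_r$. The class $\pm\kappa(\Phi M)$ restricts on $Z_r^\circ$ to that of
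an irreducible vector bundle. By Corollary \ref{strict} (iii), exactly one
composition factor, counted with multiplicity, is not killed by $\iG_{r-1}$. For
$r=0$, this already means that $\Phi M$ is simple. For $r>0$, let $P$ be the Koszul
complex on a $G$-stable space of generators of $\iG_{r-1}$. Since $M$ is an
intermediate extension, $P\otimes M$ lies in perverse degrees $<0$, and
$P^*\otimes M$ lies in perverse degrees $>0$. The same is then true for $\Phi M$. So
$\Phi M$ has no non-zero subobject or quotient killed by $\iG_{r-1}$, and it is
simple.

Write $\Phi M_\nu=\IC_{\tilde\nu}$. By (\ref{same}), we have
$\ch M_\nu=\sum\chi_{\tilde\nu\nu'}R_{\nu'}$. Apply Lemma \ref{res}, taking the residues
in decreasing order. We find that only types with $r'\le r$ occur in this sum, and
that
\begin{equation}\label{top}
\sum_{\nu'=(r,\a',\b')}\chi_{\tilde\nu\nu'}\ m_{\a'}(y)s_{\b'}(t')=\ch L(\a)(y)\cdot\ch L(\b)(t').
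\end{equation}
In particular, the map $\nu\mapsto\tilde\nu$ is injective. We show by induction on $r$
that it is the identity. The types with fewer than $r$ pairs are already in its
image, so $\tilde\nu$ has exactly $r$ pairs. It therefore occurs in (\ref{top}), where
it is the largest type. On the right-hand side, every term has $\a'\le\a$ and
$\b'\le\b$, so the largest type is $\nu$. Hence $\tilde\nu=\nu$. This proves (i) and
(ii), and (iii) is (\ref{top}).
\end{proof}

\section{Case-by-case analysis}\label{cases}

We now specialize the theorem to some families of orbits. The first two have been
computed before by topological methods, and serve as a check.

\subsection{The minimal orbit}

Let $\nu$ and $\nu'$ be the types of the minimal orbit and of the zero orbit, in rank
$k$. In type $C_k$, we take $n=2k$. Then $\nu=(1,0^{2k-2},-1)$ has fewer pairs than
$\nu'=(0^{2k})$, so $\chi_{\nu\nu'}=0$.

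In types $D_k$ and $B_k$, we take $n=2k$ and $n=2k+2$ respectively. Both types have
$r=k$ and the same $\b$, with $\a=(2,1^{k-2},0)$ and $\a'=(1^k)$. So $\chi_{\nu\nu'}$ is
the dimension of the zero weight space of the simple quotient of $\mathfrak{sl}_k$. It
is $k-1$ if $k$ is odd, and $k-2$ if $k$ is even.

In characteristic zero, the corresponding Euler characteristic is the number of long
simple roots. Formula (\ref{dec}) gives the decomposition numbers below. In each case
we find the dimension of $\kk\otimes H^{\mathrm{mid}}$, where $H^{\mathrm{mid}}$ is the
middle integral cohomology group of the minimal orbit, as computed in \cite{MIN}.
\[
\begin{array}{|l|c|c|c|c|c|}
\hline
&B_k,\ k\text{ odd}&B_k,\ k\text{ even}&C_k&D_k,\ k\text{ odd}&D_k,\ k\text{ even}\\
\hline
\text{decomposition number}&0&1&1&1&2\\
H^{\mathrm{mid}}&\ZM/k&\ZM/k&\ZM/2&\ZM/4&(\ZM/2)^2\\
\hline
\end{array}
\]

\subsection{The subregular orbit}

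For $Sp_{2k}$, with $k\ge3$, take $\l=(2k)$, $\mu=(2k-2,2)$ and $n=2$. Both types are
regular, with $\b=(k-1,0)$ and $\b'=(k-2,1)$. So $\chi_{\l\mu}$ is $-1$ if $k$ is odd,
and $0$ if $k$ is even. This agrees with the value for the surface singularity of type
$D_{k+1}$ \cite{DEC}.

\subsection{Distinguished orbits of symplectic groups}

For a partition $\b$ with at most $n$ parts, put $\l(\b)=2\b+(2n,\ldots,4,2)$. These are
the distinguished symplectic orbits with $n$ parts.

\begin{cor}\label{schur}
There are local systems $\LC_\b$ of rank one on the orbits $\OC_{\l(\b)}$, in
characteristic zero, such that $d_{(\l(\b),\LC_\b),\l(\gamma)}$ is the multiplicity of
$L(\gamma)$ in the Weyl module of highest weight $\b$, whenever $|\b|=|\gamma|$. Thus the
decomposition matrix of every Schur algebra in characteristic $2$ is a submatrix of that
of a symplectic nilpotent cone, on the distinguished orbits.
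\end{cor}

\begin{proof}
In characteristic zero, the orbit $\l(0)$ carries Lusztig's cuspidal local system
\cite{ICC}, which is clean \cite{CS}. Pull it back to $\XC$, and apply the Hecke operator
of highest weight $\b$. Proposition \ref{char} holds for any field of coefficients. So we
get a perverse sheaf $K$ such that $f_K$ is the characteristic function of the orbit
$\l(\b)$. In characteristic zero, all the stalks of a simple perverse sheaf lie in degrees
of the same parity \cite[\S 24]{CS}, so its function is non-negative. Hence $K$ is simple,
and it comes from a local system $\LC_\b$ of rank one. Up to a power of the determinant,
its character is $s_\b$, while that of $\IC_{\nu(\l(\gamma))}$ is $\ch L(\gamma)$.
\end{proof}

\subsection{One pair of equal parts}

If $r=1$, then $M_\nu$ lives on the closure of the minimal nilpotent orbit of $G$. Let $j$
be the inclusion of this orbit, and let $\EC$ be the vector bundle attached to
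$L(\a)\otimes L(\b)$. Then $M_\nu=\tau_{\le-1}(Rj_*\EC[n-1])$. Theorem \ref{main} (ii) becomes
\[
\sum_{\nu'}\chi_{\nu\nu'}R_{\nu'}=\sum_{i=0}^{n-2}(-1)^{n-1-i}\ch H^i(Z_1^\circ,\EC).
\]
The terms with $r'=1$ are given by the product formula. The remaining ones, with $\nu'$
regular, are governed by the coherent cohomology of the minimal orbit of $\gl_n$ in
characteristic $2$.

\begin{thebibliography}{BGMRR}

\bibitem[AHJR]{AHJR} P.~Achar, A.~Henderson, D.~Juteau and S.~Riche, Modular generalized
Springer correspondence II: classical groups, \emph{J. Eur. Math. Soc.} 19 (2017), 1013--1070.

\bibitem[ArB]{ArB} D.~Arinkin and R.~Bezrukavnikov, Perverse coherent sheaves,
\emph{Mosc. Math. J.} 10 (2010), 3--29.

\bibitem[AB]{AB} S.~Arkhipov and R.~Bezrukavnikov, Perverse sheaves on affine flags and
Langlands dual group, \emph{Israel J. Math.} 170 (2009), 135--183.

\bibitem[BGMRR]{BGMRR} R.~Bezrukavnikov, D.~Gaitsgory, I.~Mirkovi\'c, S.~Riche and L.~Rider,
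An Iwahori--Whittaker model for the Satake category, \emph{J. \'Ec. polytech. Math.} 6 (2019), 707--735.

\bibitem[Ch]{CHEN} T.-H.~Chen, Geometric Langlands on the twistor $\PM^1$ and relative
derived Satake, arXiv:2612.00877.

\bibitem[CY1]{CY1} T.-H.~Chen and L.~Yi, Loop spaces, twistor $\PM^1$ and tempiric
parameters, arXiv:2609.16246.

\bibitem[CY2]{CY2} T.-H.~Chen and L.~Yi, Singularities of orbit closures in loop spaces of
symmetric varieties II: twisted cases, arXiv:2609.39079.

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, Whittaker patterns in the geometry
of moduli spaces of bundles on curves, \emph{Ann. of Math.} 153 (2001), 699--748.

\bibitem[Ga]{GAI} D.~Gaitsgory, Construction of central elements in the affine Hecke algebra
via nearby cycles, \emph{Invent. Math.} 144 (2001), 253--280.

\bibitem[Ja]{JAN} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition,
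Amer. Math. Soc., 2003.

\bibitem[Ju1]{MIN} D.~Juteau, Cohomology of the minimal nilpotent orbit,
\emph{Transform. Groups} 13 (2008), 355--387.

\bibitem[Ju2]{DEC} D.~Juteau, Decomposition numbers for perverse sheaves,
\emph{Ann. Inst. Fourier} 59 (2009), 1177--1229.

\bibitem[Ju3]{THESE} D.~Juteau, \emph{Correspondance de Springer modulaire et matrices de
d\'ecomposition}, thesis, arXiv:0901.3671.

\bibitem[Ju4]{MSC} D.~Juteau, Modular Springer correspondence, decomposition matrices and
basic sets, arXiv:1410.1471.

\bibitem[KP]{KP} H.~Kraft and C.~Procesi, On the geometry of conjugacy classes in classical
groups, \emph{Comment. Math. Helv.} 57 (1982), 539--602.

\bibitem[Lu1]{GREEN} G.~Lusztig, Green polynomials and singularities of unipotent classes,
\emph{Adv. Math.} 42 (1981), 169--178.

\bibitem[Lu2]{ICC} G.~Lusztig, Intersection cohomology complexes on a reductive group,
\emph{Invent. Math.} 75 (1984), 205--272.

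\bibitem[Lu3]{CS} G.~Lusztig, Character sheaves V, \emph{Adv. Math.} 61 (1986), 103--155.

\bibitem[Ma]{MAU} C.~Mautner, A geometric Schur functor, \emph{Selecta Math.} 20 (2014), 961--977.

\bibitem[MvdK]{MvdK} V.~B.~Mehta and W.~van der Kallen, A simultaneous Frobenius splitting for
closures of conjugacy classes of nilpotent matrices, \emph{Compositio Math.} 84 (1992), 211--221.

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, Geometric Langlands duality and representations
of algebraic groups over commutative rings, \emph{Ann. of Math.} 166 (2007), 95--143.

\bibitem[Vo]{VOG} D.~Vogan, Associated varieties and unipotent representations, in
\emph{Harmonic analysis on reductive groups}, Birkh\"auser, 1991, 315--388.

\end{thebibliography}

\end{document}
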